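\documentclass[aps,prl,reprint,amsmath,amssymb]{revtex4-2}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\thetheorem}{S\arabic{theorem}}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}

\begin{document}
\title{Kosterlitz--Thouless Law and Its Deformations in Inverse-Square Ising Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For ferromagnetic Ising chains with $n^2J_n\to B>0$, the disordered
susceptibility is comparable to the inverse of the field at which the
magnetization reaches any fixed level below the critical jump. It is also
the only length in the two-point function. Combined with Bhattacharya's
renormalization map, this proves the Kosterlitz--Thouless law for an exact
tail: $\log\chi=\pi/\sqrt{\lambda\tau}+O(\log\tau^{-1})$, where the same
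$\lambda$ gives the ordered cusp. Both thermal laws are determined for every
relative tail correction $c/(\log n)^\gamma$. For $\gamma=1$ and $c<1$ they
share the exponent $2/(1+\sqrt{9-8c})$.
\end{abstract}
\maketitle

An Ising chain with couplings $J_n\sim B/n^2$ orders
discontinuously~\cite{Thouless,ACCN}, and the size of its jump is fixed by
$2\beta_cBm_c^2=1$~\cite{Jump}. Scaling theory also predicts that, at a
distance $\tau$ on the disordered side, the susceptibility diverges as
$\exp(C/\sqrt\tau)$~\cite{AYH,Kosterlitz,LM}. Does it, and what determines $C$?

Bhattacharya~\cite{UCR} recently constructed a renormalization map for these
chains. That work found the critical profile, a square-root cusp for an exact
tail, and a linear cusp for a relative correction $c/\log n$ with $c>1$.
For the susceptibility it gave lower bounds only: the disordered orbit leaves
the domain of the map while the magnetization is still near $m_c$. We prove
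the matching upper bound by a percolation argument. We then solve the map on
both sides of the transition for corrections $c/(\log n)^\gamma$ of either
sign. An analogous essential singularity has been announced for the planar XY
model~\cite{XY}.

\emph{One length in the disordered phase.---}
The spins $\sigma_i=\pm1$ have Gibbs exponent
\begin{equation}\label{model}
\begin{gathered}
\beta\sum_{i<j}J_{j-i}\sigma_i\sigma_j+h\sum_i\sigma_i,\\
0\le J_n<\infty,\qquad n^2J_n\to B>0.
\end{gathered}
\end{equation}
Let $m_\beta(h)$ be the magnetization for $h>0$, and put
$m_\beta=m_\beta(0+)$, $\beta_c=\inf\{\beta:m_\beta>0\}$ and
$m_c=m_{\beta_c}$. For $\beta<\beta_c$ the sum
$\chi_-(\beta)=\sum_r\langle\sigma_0\sigma_r\rangle_\beta$ is
finite~\cite{DT}. Constants may depend on $J$, and $\asymp$ denotes a ratio
bounded between two positive constants.

Fix any level $m_*\in(0,m_c)$. For all $\beta<\beta_c$ and $h>0$,
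\begin{equation}\label{criterion}
m_\beta(h)\le m_*\quad\Longrightarrow\quad\chi_-(\beta)\le C_{m_*}/h .
\end{equation}
Concavity in the field~\cite{GHS} gives $\chi_-\ge m_\beta(h)/h$, so the bound
has the right order at the field where $m_\beta(h)=m_*$. No level above $m_c$
is possible, since $\chi_-\to\infty$ at $\beta_c$. Uniformly in $r$ and in
$\beta_c/2\le\beta<\beta_c$, we also obtain
\begin{equation}\label{twopoint}
\langle\sigma_0\sigma_r\rangle_\beta\asymp
\bigl(1+|r|/\chi_-(\beta)\bigr)^{-2}.
\end{equation}
Every law for $\log\chi_-$ below is therefore a law for the correlation length
as well. The tail $\chi_-^2/r^2$ was known at fixed temperature~\cite{Aoun};
uniform estimates exist for long-range percolation with slower
decay~\cite{Hutchcroft}. Equations~\eqref{criterion} and \eqref{twopoint} use
only the jump relation and classical inequalities. The remaining results also
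use the map of Ref.~\cite{UCR}, which we state in End Matter and do not reprove.

\emph{The Kosterlitz--Thouless law.---}
Write $\chi_-=\chi_-(\beta_c-\tau)$ and, following Ref.~\cite{UCR},
\begin{equation}\label{defs}
\begin{split}
E_+(\tau)&=2(\beta_c+\tau)Bm_{\beta_c+\tau}^2-1,\\
S(R)&=(2/m_c)\,[m_{\beta_c}(1/R)-m_c].
\end{split}
\end{equation}
Let $J_n=B/n^2$ for all large $n$; the pure chain is an example. The limit
$\lambda_J=\lim_{\tau\downarrow0}E_+^2/\tau$ is positive and
finite~\cite{UCR}. We prove $E_+=\sqrt{\lambda_J\tau}+O(\tau)$ and
\begin{equation}\label{KT}
\boxed{\ \log\chi_-=\frac{\pi}{\sqrt{\lambda_J\tau}}
+O\Bigl(\log\frac1\tau\Bigr).\ }
\end{equation}
The nonuniversal constant cancels between the two phases:
\begin{equation}\label{product}
\frac{m_{\beta_c+\tau}-m_c}{m_c}\,\log\chi_-(\beta_c-\tau)
\longrightarrow\frac\pi2 .
\end{equation}
This is the value predicted by the truncated flow of
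Refs.~\cite{AYH,Kosterlitz}.

\emph{Five microscopic regimes.---}
Now suppose that, for some $c\in\mathbb R$, $0<\gamma\le1$ and $\alpha>0$,
\begin{equation}\label{tail}
\frac{n^2J_n}{B}=1+\frac{c}{(\log n)^\gamma}
+O\bigl((\log n)^{-1-\alpha}\bigr).
\end{equation}
Corrections with $\gamma>1$ belong to the error term and are covered by
$c=0$, $\gamma=1$. Table~\ref{tab} gives the critical profile and both thermal
laws in every case. For $\gamma=1$ and $c<1$,
\begin{equation}\label{nu}
\begin{gathered}
E_+\sim\kappa_J\tau^\nu,\qquad E_+\log\chi_-\to\mathcal U(c),\\
\nu=\frac{2}{1+\sqrt{9-8c}}.
\end{gathered}
\end{equation}
The number $\mathcal U(c)\in(0,\infty)$ depends on $c$ alone, and
$\mathcal U(0)=\pi$. The exponent $\nu$ runs through $(0,1)$. The last row of
the table supplies every exponent above one.

For $c>1$, Ref.~\cite{UCR} proved $S$, $E_+$ and the lower bound in the fourth
row; the table turns that bound into an equivalent. The first two entries of
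the second row for an exact tail, and the criterion behind the linear cusp in
the last row, also come from that work.

\begin{table*}[t]
\caption{Leading equivalents for the tails \eqref{tail}, with $t=\log R$ and
$\ell_\tau=\log(1/\tau)$. The constants $A_J,\kappa_J>0$ depend on the
interaction. In the first three rows $m_{\beta_c+\tau}-m_c\sim m_cE_+/2$.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{llccc}
 & Tail & $S(R)$ & $E_+(\tau)$ & $\log\chi_-(\beta_c-\tau)$\\ \hline
1 & $\gamma<1$, $c<0$ & $|c|t^{-\gamma}$ & $|c|(\log\chi_-)^{-\gamma}$ &
 $\bigl[(1-\gamma)\ell_\tau/\sqrt{8|c|\gamma}\,\bigr]^{2/(1-\gamma)}$\\
2 & $\gamma=1$, $c<1$ & $(1-c)/t$ & $\kappa_J\tau^\nu$ & $\mathcal U(c)/E_+$\\
3 & $\gamma=1$, $c=1$ & $1/(2t\log t)$ & $\kappa_J\tau\ell_\tau$ &
 $(\log\ell_\tau)/(2E_+)$\\
4 & $\gamma=1$, $c>1$ & $A_Jt^{1-2c}$ & $\kappa_J\tau$ & $(c-1)\ell_\tau/E_+$\\
5 & $\gamma<1$, $c>0$ & $A_Jt^\gamma e^{-2ct^{1-\gamma}/(1-\gamma)}$ &
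 $\kappa_J\tau$ & $\bigl[c/((1-\gamma)E_+)\bigr]^{1/\gamma}$
\end{tabular}
\end{ruledtabular}
\end{table*}

\emph{A bound for every tail.---}
With no hypothesis beyond Eq.~\eqref{model},
\begin{equation}\label{logsquare}
\frac{\log\chi_-}{\log^2(1/\tau)}\longrightarrow\infty .
\end{equation}
Reference~\cite{UCR} has the first power of the logarithm. The second power is
optimal, as the first row of the table shows when $\gamma\downarrow0$.

\emph{Physical origin of the relations.---}
In the random-cluster representation, long bonds matter only between large
clusters, and their effective strength carries the square of the density of
those clusters. Aizenman and Newman used this to cut the
chain~\cite{AN,ACCN}; see Refs.~\cite{DGT,WLCY} for multiscale versions.
Those arguments start from a cut at one fixed scale, whose probability is not
uniform as $\beta\uparrow\beta_c$.

We obtain uniformity by treating the two spin signs separately. At microscopic
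resolution, large clusters have total density at most about $m_c$. If the
magnetization of an interval is below $m_c$ in absolute value, each sign has
density strictly below $m_c=(2\beta_cB)^{-1/2}$. Each sign then has a cut
somewhere in the interval, with probability bounded below at every length.
The two cuts need not coincide, because a cluster has only one sign.

The thermal laws follow by subtracting the critical orbit from the detuned
one. For $\gamma=1$, $c<1$, the logarithmic ratio of wall activities solves
\begin{equation}\label{ode}
z_\pm''=\frac{1-c}{t^2}\,f_\pm(z_\pm),\qquad
z_\pm(t)\sim t^{1/\nu}\quad(t\downarrow0),
\end{equation}
in rescaled logarithmic length, where $f_+(z)=1-e^{-2z}$ and
$f_-(z)=e^{2z}-1$. The final slope of $z_+$ gives $E_+$, and the blow-up time
$T_-$ of $z_-$ gives $\log\chi_-$. Hence
\begin{equation}\label{U}
\mathcal U(c)=z_+'(\infty)\,T_-.
\end{equation}
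At $c=0$ the solutions are $\log[\sinh(\sqrt6t)/(\sqrt6t)]$ and
$\log[\sqrt6t/\sin(\sqrt6t)]$, so $\mathcal U(0)=\pi$.

Equation~\eqref{KT} determines $\chi_-$ up to powers of $\tau$. We do not
obtain its prefactor. With the present method that would require convergence
of the cubic coefficient of the map, which Ref.~\cite{UCR} only bounds.

\paragraph*{Data and code availability.}
No data or code were used. The proofs follow the End Matter.

\clearpage
\onecolumngrid
\section*{End Matter}
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}

\paragraph*{A. The imported map.}
We use the following results of Ref.~\cite{UCR}; section numbers in this
paragraph refer to its supplement. Write $\Delta x_j=x_{j+1}-x_j$ and
$\epsilon_n=n^2J_n/B-1$. For each $J$ in Eq.~\eqref{model} there are lengths
$H_j=H_0e^{bj}$, $b>0$, and an orbit $X_j=(u_j,v_j)$, $v_j>0$, whose initial
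point is a $C^2$ function of $\beta$ near $\beta_c$.

(I) \emph{Map} (Secs.~S1--S2). In a fixed small box about the origin,
\begin{equation}\label{map}
\Delta u_j=-k_j(X_j)v_j^2,\qquad
\Delta\log v_j=-u_j-(1+u_j/b)a_j+g_j(X_j)v_j^2 .
\end{equation}
The functions $k_j,g_j$ and the numbers $a_j\to0$ do not depend on $\beta$.
The functions and their first derivatives are uniformly bounded,
$k_j\ge k_->0$, and $|k_j-1|\le C(|u|+v+\bar\sigma_j)$. For some $\vartheta<1$,
\begin{equation}\label{sigma}
\bar\sigma_j\le C\sum_{i\le j}\vartheta^{j-i}
\Bigl[H_i^{-1}+H_i^{-1}\sum_{n<H_i}|\epsilon_n|
+\sup_{n\ge H_i}|\epsilon_n|\Bigr]\longrightarrow0 .
\end{equation}
Let $P_R(k)=\psi(k)^2e^{-2R^2(1-\cos k)}$, where $\psi$ is a fixed smooth
cutoff equal to one near zero. With a fixed finite-range interaction
$J^{\rm core}$,
\begin{equation}\label{shell}
a_j+b=\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,(P_{H_j}-P_{H_{j+1}})(k)
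\sum_{n\ge1}\frac{J_n-J_n^{\rm core}}{B}\,\frac{1-\cos nk}{1-\cos k}.
\end{equation}

(II) \emph{Critical and ordered orbits} (Secs.~S2--S3). Both stay in the box.
At $\beta_c$, $u_j^c\downarrow0$ and $S(R)\sim u_j^c/b$ for
$H_j\le R<H_{j+1}$. At $\beta_c+\tau$, $u_j\downarrow bE_+(\tau)$.

(III) \emph{Transversality} (Secs.~S2, S4). The tangent
$\partial_\beta(u_j,-\log v_j)$ at $\beta_c$ is a sum of two vectors. The
components of the first are at least positive multiples of $1$ and $j$.
Those of the second are $o(1)$ and $O(1)$. Thus both components of the
tangent are positive for large $j$.

(IV) \emph{Exit} (Sec.~S4). Fix a small $\varepsilon>0$ and a late index
$J_\varepsilon$. The orbit at $\beta=\beta_c-\tau$ stays in the box through the
finite index $N=\min\{j\ge J_\varepsilon:v_j\ge\varepsilon\}$, which diverges as
$\tau\downarrow0$. There $v_N=\varepsilon+O(\varepsilon^2)$ and
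$u_N=-\varepsilon+O(\varepsilon^2)$. The Ward identity and the positive-source
response theorem of Sec.~S2 give, at a field $h_N\asymp1/H_N$,
\begin{equation}\label{readout}
2\beta B\,m_\beta(h_N)^2=1+u_N/b+O(\varepsilon^2)+o_\tau(1).
\end{equation}

(V) \emph{Exact tail} (Sec.~S5). Here $|a_j|+\bar\sigma_j=O(\vartheta^j)$,
$u_j^c\sim v_j^c\sim1/j$ and $(u_j^c)^2-(v_j^c)^2=O(j^{-3})$. The tangent
$T_j=\partial_\beta X_j|_{\beta_c}$ is $O(j)$. For $\tau=|\beta-\beta_c|$ and
$\tau j^2$ below a small constant,
\begin{equation}\label{taylor}
|X_j-X_j^c-(\beta-\beta_c)T_j|\le C\tau^2j^3 .
\end{equation}
This is stated there for $\beta>\beta_c$; its proof does not use the sign.
The reduction in Sec.~S2 bounds six derivatives of the map, so $k_j,g_j$ have
bounded second derivatives. We need (V) only for the remainders in
Eq.~\eqref{KT} and in $E_+$.

\paragraph*{B. The stopping scale is the susceptibility.}
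Fix $\varepsilon$ small. Since $2\beta B\to m_c^{-2}$, Eq.~\eqref{readout} gives
$m_c/2\le m_\beta(h_N)\le m_c(1-\varepsilon/4b)$ for small $\tau$.
Equation~\eqref{criterion} and $\chi_-\ge m_\beta(h_N)/h_N$ now yield
\begin{equation}\label{stop}
\chi_-\asymp H_N,\qquad \log\chi_-=bN+O(1),
\end{equation}
for every interaction in Eq.~\eqref{model}. The residual $\log\chi_--bN$,
bounded below in Ref.~\cite{UCR}, is therefore bounded above too.

\clearpage
\begin{center}{\large\bfseries Supplemental Material}\end{center}
\setcounter{secnumdepth}{2}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thesection}{S\arabic{section}}

\section{The magnetization criterion}

\begin{theorem}[Susceptibility and two-point function]\label{thm:criterion}
Equations~\eqref{criterion} and \eqref{twopoint} hold for every interaction in
Eq.~\eqref{model}.
\end{theorem}

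Fix $m_*<m_c$, $\beta<\beta_c$ and $h$ with $m_\beta(h)\le m_*$. Since
$m_\beta(h)\ge\tanh h$, the field is bounded in terms of $m_*$. Constants in
this section depend only on $J$ and $m_*$, unless indicated otherwise.

Truncate the interaction to $J_n\ind_{n\le K}$. Let $\PP$ be the
Edwards--Sokal coupling~\cite{ES} of its unique Gibbs state. Given the spins,
the bonds are independent. A bond of length $r\le K$ is open with probability
$1-e^{-2\beta J_r}$ if its spins agree, and is closed otherwise. Given the
bonds, the clusters $\mathcal C$ are finite and carry independent fair signs.
The two-point function is $G_K(x)=\PP(0\leftrightarrow x)$.

Let $\Lambda$ be finite, $t>0$, and let $\zeta_x\in[-1,1]$ be functions of the
bonds. Then
\begin{equation}\label{moment}
\E\,e^{t\sum_\Lambda\zeta_x\sigma_x}
\le\E\prod_{\mathcal C}\cosh(t|\mathcal C\cap\Lambda|)
=\E\,e^{t\sum_\Lambda\sigma_x}\le e^{t|\Lambda|m_\beta(t)}.
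\end{equation}
The first two relations follow by averaging the signs. For the last,
differentiate the logarithm in $t$. The derivative is the total magnetization
of $\Lambda$ in a field supported on $\Lambda$, which is at most
$|\Lambda|m_\beta(t)$ by the Griffiths inequalities~\cite{GKS}.

\subsection{Good intervals}

Put $\epsilon=(m_c-m_*)/6$. Because $2\beta_cBm_c^2=1$, we can fix
$0<\delta\le\epsilon/8$ with
\begin{equation}\label{s}
s:=2\beta_cB\,[(m_c-\epsilon)(m_c+2\delta)+\delta]<1 .
\end{equation}
Let $n$ be a large integer, fixed by the next two proofs. Divide $\mathbb Z$
into \emph{cells} $((i-1)\ell,i\ell]$ of length $\ell=n^4$. The
\emph{environment} $\mathcal E$ consists of all spins and all bonds inside
cells. Given $\mathcal E$, the other bonds are independent.

A \emph{piece} is a cluster of the bonds inside one cell. It is \emph{small} if
it has fewer than $n$ sites and avoids the first and last $n^2$ sites of its
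cell. Sites outside small pieces are \emph{terminals}. Let $w_i^\pm$ be the
fraction of sites in cell $i$ that are terminals of spin $\pm1$. The cell is
\emph{heavy} if $w_i^++w_i^->m_c+\delta$. Intervals will be unions of cells.
An interval of $M$ cells is \emph{good} if
\[
\text{(G1) at most $\delta^2M$ of its cells are heavy,}\qquad
\text{(G2) }\Bigl|\sum_i(w_i^+-w_i^-)\Bigr|\le(m_*+\epsilon)M .
\]

\begin{lemma}[Bad intervals]\label{lem:bad}
Consider $k$ disjoint intervals of length at least $A/h$. The probability that
all violate {\rm(G1)} is at most $p(A)^k$, and the same holds for {\rm(G2)}.
Here $p(A)\to0$ as $A\to\infty$, independently of $\beta,h,K$.
\end{lemma}
\begin{proof}
For (G2), apply Eq.~\eqref{moment} with $t=h$. Take $\zeta_x$ to be the
indicator of terminals times one sign for each interval. Markov's inequality
and a sum over the signs give $(2e^{-\epsilon A})^k$.

For (G1), fix $t>0$ with $m_{\beta_c}(t)\le m_c+\delta/2$. At most $2n^3$
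terminals of a cell lie in pieces with fewer than $n$ sites. A heavy cell thus
has at least $(m_c+\delta-2/n)\ell$ sites in pieces of size at least $n$.
Also $\log\cosh(tx)\ge(t-n^{-1}\log2)x$ for $x\ge n$. If every cell in a union
$\Lambda$ of cells is heavy, the product in Eq.~\eqref{moment} is therefore at
least $\exp[(t-n^{-1}\log2)(m_c+\delta-2/n)|\Lambda|]$. For large $n$ this event
has probability at most $e^{-t\delta|\Lambda|/4}$. Summing over the sets of heavy
cells, an interval of $M$ cells contributes a factor
$2^Me^{-t\delta^3\ell M/4}\le e^{-M}$. Finally $M\ge A/(h\ell)$.
\end{proof}

\subsection{A uniform barrier}

The next lemma is the splitting argument of van den Berg and Kesten~\cite{BK}.

\begin{lemma}[Independent links]\label{lem:split}
Take finitely many independent bonds and finitely many sets of bonds, called
links. A link is open if all its bonds are. Let $\mathcal F$ be a collection of
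families, each made of pairwise disjoint links. The probability that some
family in $\mathcal F$ is entirely open does not decrease if the links are made
independent with the same marginals.
\end{lemma}
\begin{proof}
Give each link its own copy of each of its bonds, with all copies of a bond
initially equal. Make the copies independent, one bond $e$ at a time, and
condition on all other variables. If the event does not depend on the copies
of $e$, nothing changes. Otherwise some family lacks only $e$, and exactly one
of its links contains $e$. Opening that copy suffices, so the new probability
is at least the old value $\PP(e\text{ is open})$.
\end{proof}

For an interval $I$, let $\mathcal B(I)$ be the event that no open path of
bonds of length at most $|I|$ joins a site to the left of $I$ to a site on its
right. It is decreasing and depends only on such bonds with an endpoint in $I$.

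\begin{proposition}[Barrier]\label{prop:barrier}
There are $q>0$ and $M_0$ such that $\PP(\mathcal B(I)\mid\mathcal E)\ge q$
whenever $I$ is good and has at least $M_0$ cells.
\end{proposition}
\begin{proof}
The two spin signs use disjoint bonds. It suffices to block paths of one sign,
say $+$, with probability bounded below. Number the cells of $I$ from $1$ to
$M$. Count all sites outside $I$ as terminals. Use only bonds of length at most
$|I|$ that join $+$ spins in different cells and have an endpoint in $I$.

A \emph{link} is a sequence of distinct such bonds that starts and ends at
terminals, with consecutive bonds attached to a common small piece. A crossing
contains a self-avoiding one whose interior lies in $I$. Cutting it at its
terminals gives bond-disjoint links and steps inside cells. For every
$1\le z<M$, one of these links joins a cell $i\le z$ to a cell $i'>z$. By
Lemma~\ref{lem:split}, we may take the links independent. We must then show
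that, with probability bounded below, some $z$ is spanned by no open link.

\emph{Link intensities.} Let $\lambda_{ii'}$ be the sum of
$-\log(1-\PP(\text{link open}\mid\mathcal E))$ over links from cell $i$ to cell
$i'>i$. We claim that, for large $n$ and then large $r_0$,
\begin{equation}\label{lambda}
\lambda_{ii'}\le\frac{C}{(i'-i)^2}\quad\text{always},\qquad
\lambda_{ii'}\le2\beta_cB\,\frac{w_i^+w_{i'}^++\delta}{(i'-i)^2}
\quad\text{if }1\le i\le i'-r_0,\ i'\le M .
\end{equation}
A one-bond link from $x$ to $y$ contributes at most $2\beta_cJ_{|x-y|}$. By
$r^2J_r\to B$, these links satisfy Eq.~\eqref{lambda} with $\delta/2$ in place
of $\delta$.

In a link of $k\ge2$ bonds, each bond touches a small piece and so has length
above $n^2$. Put $\mathsf j(x,y)=2\beta_cJ_{|x-y|}\ind_{|x-y|>n^2}$. Let
$\mathsf k(x,y)$ indicate that $x,y$ lie in one small piece. Both matrices are
symmetric, with row sums at most $C_J/n^2$ and $n$, where $C_J$ does not depend
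on $n$. The probabilities of the $k$-bond links from $x$ to $y$ sum to at most
$[\mathsf j(\mathsf k\mathsf j)^{k-1}](x,y)\le(C_J/n)^{k-1}$.

If $|x-y|\ge2k\ell$, one of the bonds has length at least $|x-y|/2k$. Choose its
position, bound it by its supremum, and sum the two sides from $x$ and from
$y$. This gives $C_J'k^3(C_J/n)^{k-1}|x-y|^{-2}$. The terms with
$k>|x-y|/2\ell$ are exponentially small in $|x-y|/\ell$. The total over $k\ge2$
is thus bounded, and is at most $C_J''/(n|x-y|^2)$ for large $|x-y|$. Each such
link has probability at most $1/2$, and $-\log(1-p)\le2p$ for $p\le1/2$. This
proves Eq.~\eqref{lambda}.

\emph{Candidate cuts.} By (G1) and (G2),
$\sum_{i=1}^Mw_i^+\le\frac12(m_c+2\delta+m_*+\epsilon)M\le(m_c-2\epsilon)M$.
The walk $z\mapsto\sum_{i=1}^z(m_c-\epsilon-w_i^+)$ starts at zero, ends at or
above $\epsilon M$, and has steps at most one. It therefore equals its running
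maximum at $\epsilon M$ or more indices $z$.

Discard $z$ if some interval of cells $(z,z+k]$ in $I$ has a heavy fraction above
$\delta$. Selecting disjoint such intervals from left to right shows, by (G1),
that at most $\delta M$ indices are discarded. Discard also those within
$\epsilon M/8$ of either end. For $M\ge16/\epsilon$ there remains a set
$\mathcal Z$ with $|\mathcal Z|\ge\epsilon M/2$. For $z\in\mathcal Z$ and all
sums inside $I$,
\begin{equation}\label{averages}
\sum_{z-k<i\le z}w_i^+\le(m_c-\epsilon)k,\qquad
\sum_{z<i\le z+k}w_i^+\le(m_c+2\delta)k .
\end{equation}

\emph{Second moment.} We count cuts with inverse-probability weights, as in
random covering~\cite{Shepp} and in the weighted cut estimate of
Ref.~\cite{UCR}. Let $A_z$ be the event that no open link spans $z$.
For $z\le z'$ in $\mathcal Z$,
\[
\log\frac{\PP(A_z\cap A_{z'})}{\PP(A_z)\PP(A_{z'})}
=\sum_{i\le z,\ i'>z'}\lambda_{ii'}\le s\log\frac{M}{1+z'-z}+C .
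\]
Indeed, there are $O(M^2)$ relevant pairs with a cell outside $I$, each at
distance at least $\epsilon M/8$. They contribute $O(1)$, as do pairs closer than
$r_0$. For the others, $(i'-i)^{-2}$ decreases as either cell moves outward.
Summation by parts with Eq.~\eqref{averages} replaces $w_i^+$ by $m_c-\epsilon$
and then $w_{i'}^+$ by $m_c+2\delta$. The remaining sum of $(i'-i)^{-2}$ is at
most $\log[M/(1+z'-z)]+C$.

The variable $|\mathcal Z|^{-1}\sum_{z\in\mathcal Z}\ind_{A_z}/\PP(A_z)$ has
mean one. Its second moment is bounded because $s<1$. By Cauchy--Schwarz it is
positive with probability bounded below.
\end{proof}

\subsection{From barriers to correlations}

Let $\mathcal R$ be the largest distance from $0$ to a site of its cluster.

\begin{lemma}[Cluster radius]\label{lem:radius}
{\rm(a)} For each $\eta>0$ there is $A$ with $\PP(\mathcal R>A/h)\le\eta$ for
all $K$. {\rm(b)} There is $A_0$ such that
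$\PP(\mathcal R>kK)\le Ce^{-k/C}$ whenever $K\ge A_0/h$ is a multiple of $\ell$.
\end{lemma}
\begin{proof}
(a) Let $K_i=\Theta^iK_0$, with $K_0$ a multiple of $\ell$ and $\Theta\ge8$ an
integer. Let $F_i$ be the event that $\mathcal B((K_i,2K_i])$ and
$\mathcal B((-2K_i,-K_i])$ hold, and that no open bond of length in
$(K_i,K_{i+1}/2]$ touches $[-2K_i,2K_i]$. The last condition has conditional
probability at least $e^{-C}$. If both intervals are good, the FKG
inequality~\cite{FKG} gives $\PP(F_i\mid\mathcal E)\ge q'=q^2e^{-C}$.

Different $F_i$ use disjoint bonds. An open bond longer than $K_{i+1}/2$ touches
$[-2K_i,2K_i]$ with probability at most $C/\Theta$. If there is none and $F_i$
holds, then $\mathcal R\le2K_i$. Using $i=1,\dots,k$,
\[
\PP(\mathcal R>2K_k)\le(1-q')^k+Ck/\Theta+4k\,p(hK_0).
\]
Choose $k$, then $\Theta$, then $hK_0$ large.

(b) A path from $0$ beyond $kK$ crosses the $k'=\lfloor k/2\rfloor$ intervals
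$((2i-1)K,2iK]$, $1\le i\le k'$. Their barrier events use disjoint bonds.
Either $k'/2$ of them are good, or $k'/4$ of them violate the same condition.
The probability is at most $(1-q)^{k'/2}+2\cdot2^{k'}p(A_0)^{k'/4}$. Take
$p(A_0)\le2^{-8}$, and treat the negative direction in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $\chi_K=\sum_xG_K(x)$ and $V(x)=\beta J_{|x|}\ind_{|x|>K}$, so that
$\|V\|_1\le C/K$. Lemma~\ref{lem:radius} gives
\[
\chi_K\le\E(2\mathcal R+1)\le1+2A/h+2K\sum_{k\ge0}\min(\eta,Ce^{-k/C}).
\]
Choosing first $\eta$ small and then $hK$ large, we find $K\asymp1/h$ with
$\chi_K\|V\|_1\le1/2$. We may also require $J_r\ge B/(2r^2)$ for $r\ge K$.

In a finite free volume, restore the long couplings with a factor
$t\in[0,1]$. The Lebowitz inequality~\cite{Lebowitz} bounds the two-point
matrix entrywise by $\partial_tG\le GVG$. The right side increases with the
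entries, so $G$ is bounded by the series solving the equality. In infinite
volume this is the Simon--Lieb type bound~\cite{SL}
\begin{equation}\label{series}
G(x):=\langle\sigma_0\sigma_x\rangle_\beta
\le\sum_{k\ge0}(G_K*Q^{*k})(x),\qquad Q=V*G_K,\qquad\|Q\|_1\le\tfrac12 .
\end{equation}
Hence $\chi_-\le2\chi_K\le C/h$, which is Eq.~\eqref{criterion}.

Now take $m_*=m_c/2$ and $m_\beta(h)=m_*$. Then $\chi_-\ge m_*/h$, so
$\chi_-\asymp\chi_K\asymp K$. Lemma~\ref{lem:radius}(b) gives
$G_K(x)\le Ce^{-|x|/CK}$, and hence $Q(x)\le CK/(K+|x|)^2$. One step of a
$k$-fold convolution has length at least $|x|/k$, so
$Q^{*k}(x)\le Ck^32^{-k}K/(K+|x|)^2$. Equation~\eqref{series} yields the upper
bound in Eq.~\eqref{twopoint}.

For the lower bound, let $D_x$ be the cluster of $x$ formed by bonds inside
$[x-AK,x+AK]$. For a large fixed integer $A$, Lemma~\ref{lem:radius}(b) gives
$\E|D_0|\ge\chi_K/2$. This remains true in the random-cluster measure of the
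full interaction, which dominates the truncated one~\cite{ACCN}. In that
measure each bond has conditional probability at least $(1-e^{-2\beta J})/2$,
whatever the other bonds. For $|x|\ge3AK$ and $\beta\ge\beta_c/2$, every bond
between the two boxes therefore has conditional probability at least
$1/(Cx^2)$. Since $|D_0||D_x|\le Cx^2$, FKG gives
\[
G(x)\ge\frac{\E\,|D_0||D_x|}{Cx^2}\ge\frac{K^2}{C'x^2}.
\]
For $|x|<3AK$, use the Griffiths inequality $G(x)\ge G(6AK)\,G(x+6AK)$.
\end{proof}

\section{The detuned orbit for a general tail}

Put $\rho_j=(v_j^c)^2$. By (I) and (II),
$u_j^c\sim\sum_{i\ge j}\rho_i<\infty$. At $\beta_c\pm\tau$ define
\[
d_j=\pm(u_j-u_j^c),\qquad z_j=\pm\log(v_j^c/v_j).
\]
When these are nonnegative, $|v_j^2-\rho_j|=\rho_jf_\pm(z_j)$. Subtract the two
copies of Eq.~\eqref{map}. The Lipschitz bounds on $k_j,g_j$ and
$\rho_j|v_j-v_j^c|\le v_j^c|v_j^2-\rho_j|$ give
\begin{equation}\label{diff}
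\begin{split}
\Delta d_j&=[1+O(e_j)]\,\rho_jf_\pm(z_j)+O(\rho_jd_j),\\
\Delta z_j&=[1+O(|a_j|+\rho_j)]\,d_j+O(\rho_jf_\pm(z_j)),
\end{split}
\end{equation}
where $e_j=\bar\sigma_j+u_j^c+d_j+v_j^c+v_j$. The tangent in (III) obeys the
same recursion with $f_\pm(z)$ replaced by $2z$ and $e_j$ evaluated on the
critical orbit.

Fix a late $j_0\ge J_\varepsilon$. By (III), $d_{j_0}/\tau$ and $z_{j_0}/\tau$
have positive limits, equal for the two signs. From then on, until exit,
\begin{equation}\label{monotone}
d_{j+1}\ge(1-C\rho_j)d_j+C^{-1}\rho_j\min(z_j,1),\qquad
z_{j+1}\ge(1-C\max(\rho_j,v_j^2))z_j+d_j/2 .
\end{equation}
Both $\sum\rho_j$ and $\sum v_j^2$ are bounded, by telescoping $u_j$. Thus
$d_j,z_j$ stay positive and never decrease by more than a bounded factor. On
the ordered side $v_j\le v_j^c$, so (II) gives, for every $m\ge j_0$,
\begin{equation}\label{endpoint}
bE_+=d_m+O(u_m^c).
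\end{equation}

\begin{proposition}[All tails]
Equation~\eqref{logsquare} holds for every interaction in Eq.~\eqref{model}.
\end{proposition}
\begin{proof}
Fix a large $m$, and let $n\ge m$ be the first index with $z_n\ge1$ on the
disordered orbit. Since $v_j=v_j^ce^{z_j}$, we have $n\le N$ for small $\tau$.
Put $\omega=\sqrt{u_m^c/n}$ and $W_j=z_j+d_j/\omega$. For $m\le j<n$,
Eq.~\eqref{diff} gives $W_{j+1}\le(1+2\omega+C\rho_j/\omega)W_j$. Hence
$1\le W_n\le C_m\tau\sqrt n\,\exp(C\sqrt{nu_m^c})$, and
$\liminf N/\log^2(1/\tau)\ge1/(C^2u_m^c)$. Let $m\to\infty$ and use
Eq.~\eqref{stop}.
\end{proof}

\begin{lemma}[Final passage]\label{lem:exit}
Fix $0\le\lambda<1$. Suppose the disordered orbit has $u_m=-Q<0$ at an index
$j_0\le m\le N$, and $a_j\le\lambda Q$ for all $j\ge m$. Then
$N-m\le C_\lambda Q^{-1}[1+\log^+(Q/v_m)]$.
\end{lemma}
\begin{proof}
With $Q_j=-u_j$, Eq.~\eqref{map} gives $\Delta Q_j\ge k_-v_j^2$ and
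$\Delta\log v_j\ge(1-\lambda)Q_j-Cv_j^2$. So
$\tilde v_j=v_je^{CQ_j/k_-}\asymp v_j$ satisfies
$\Delta\log\tilde v_j\ge(1-\lambda)Q_j$. It reaches $Q$ within the stated number
of steps. Once $\min(\tilde v_j,Q_j)\ge r$, this minimum reaches $2r$ within
$C_\lambda/r$ steps, unless exit comes first. Sum over $r=Q,2Q,4Q,\dots$.
\end{proof}

\begin{lemma}[Identification of the critical orbit]\label{lem:shadow}
Let $\bar u_j\to0$ and $\bar v_j>0$ satisfy $-\Delta\bar u_j\sim\bar v_j^2$,
$\sum\bar u_j=\infty$, and
$\sum|\Delta\log\bar v_j+(1+a_j/b)\bar u_j+a_j|<\infty$. Then
$v_j^c\sim\bar v_j$ and $u_j^c\sim\bar u_j$.
\end{lemma}
\begin{proof}
Put $y_j=\bar u_j-u_j^c\to0$. Absorbing the summable terms gives a sequence
$x_j=\log(v_j^c/\bar v_j)+o(1)$ with
\[
\Delta x_j=(1+a_j/b)y_j,\qquad
\Delta y_j=\bar v_j^2\,[(1+o(1))e^{2x_j}-1+o(1)].
\]
Fix $\eta>0$ and consider late indices. If $x_j\ge\eta$ and $y_j\ge0$, both
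increase forever, contrary to $y_j\to0$. So $x_j$ decreases whenever it is at
least $\eta$. It cannot stay there, since then $y_j\le-\bar u_j/C_\eta$ and
$x_j\to-\infty$. As $\Delta x_j\to0$, we get $\limsup x_j\le\eta$. The symmetric
argument gives $\liminf x_j\ge-\eta$. Thus $v_j^c\sim\bar v_j$, and summation
gives $u_j^c\sim\bar u_j$.
\end{proof}

\section{Logarithmic tails}

\begin{theorem}[Classification]\label{thm:table}
Under Eq.~\eqref{tail}, all equivalents in Table~\ref{tab} hold, with $\nu$ and
$\mathcal U$ given by Eqs.~\eqref{nu} and \eqref{U}.
\end{theorem}

We may assume $\alpha\le\gamma$. Put $\hat c=cb^{1-\gamma}$.

\subsection{Shell defect and critical profile}

With $R=H_j$, write Eq.~\eqref{shell} as
$a_j+b=\sum_n\varphi_j(n)\,n^2(J_n-J_n^{\rm core})/B$. The integrals of
$P_{H_j}-P_{H_{j+1}}$ and of its ratio to $1-\cos k$ are $O(1/R)$ and $O(R)$.
Hence $0\le\varphi_j(n)\le C\min(1/R,R/n^2)$. The identity
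$\sum n^{-2}(1-\cos nk)=\pi|k|/2-k^2/4$ gives $\sum_n\varphi_j(n)=b+O(1/R)$.
Therefore $a_j=\sum_n\varphi_j(n)\epsilon_n+O(1/R)$.

Indices outside $[R^{1/2},R^{3/2}]$ contribute $O(R^{-1/2})$. Inside,
$\epsilon_n=c(\log R)^{-\gamma}+O((1+|\log(n/R)|)(\log R)^{-1-\alpha})$, and
$\sum\varphi_j(n)|\log(n/R)|\le C$. With Eq.~\eqref{sigma},
\begin{equation}\label{aj}
a_j=\hat c\,j^{-\gamma}+O(j^{-1-\alpha}),\qquad\bar\sigma_j=O(j^{-\gamma}).
\end{equation}
In rows 1, 2 and 3, Lemma~\ref{lem:shadow} applies with, respectively,
\begin{equation}\label{orbits}
(\bar u_j,\bar v_j^2)=
\Bigl(\frac{|\hat c|j^{-\gamma}+(1+\gamma)/2j}{1+\hat cj^{-\gamma}/b},
\frac{|\hat c|\gamma}{j^{1+\gamma}}\Bigr),\quad
\Bigl(\frac{1-c}{j},\frac{1-c}{j^2}\Bigr),\quad
\Bigl(\frac1{2j\log j},\frac1{2j^2\log j}\Bigr).
\end{equation}
In rows 4 and 5, $u_j^c>0$ gives $v_j^c\le C\exp(-\sum_{i<j}a_i)$. Then
$\sum j\rho_j$ and $\sum u_j^c$ converge. Equation~\eqref{map} now shows that
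$v_j^c$ is asymptotic to a positive multiple of $j^{-c}$ or of
$\exp[-\hat cj^{1-\gamma}/(1-\gamma)]$. Summing $\rho_j$ and using (II) gives
the column $S(R)$.

\subsection{Continuously varying exponent: row 2}

Put $\mu=1/\nu>1$, so that $\mu(\mu-1)=2(1-c)$.

\emph{Rate on the critical orbit.} The vector
$\xi_j=(\log(jv_j^c/\sqrt{1-c}),\,ju_j^c-(1-c))$ tends to zero and satisfies
\[
j\Delta\xi_j=\begin{pmatrix}0&-1\\-2(1-c)&1\end{pmatrix}\xi_j
+O(|\xi_j|^2+j^{-\alpha}).
\]
The eigenvalues are $\mu$ and $1-\mu$. Fix $0<\alpha'<\min(\alpha,\mu-1)$ and let
$\mathcal N_k=\sup_{j\ge m}\min(j,k)^{\alpha'}|\xi_j|<\infty$. Sum the unstable
component from infinity and the stable one from $m$. For large $m$ this gives
$\mathcal N_k\le C_m+\mathcal N_k/2$, uniformly in $k$. Hence
$j^2\rho_j=1-c+O(j^{-\alpha'})$.

\emph{Entrance.} Let $W_j=[(\mu-1)z_j+jd_j]/(2\mu-1)$. While $W_j\le1$,
Eq.~\eqref{diff} gives
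\[
j\Delta W_j=[\mu+O(j^{-\alpha'}+W_j)]\,W_j .
\]
The tangent obeys this without the error $W_j$, so its value is asymptotic to
$Pj^\mu$ with $P\in(0,\infty)$. While $W_j$ is small it grows at least like
$j^{\mu/2}$, so $\sum_{j_1\le i<j}W_i/i\le CW_j$ for late $j_1$. Therefore
$W_j/j^\mu=(W_{j_1}/j_1^\mu)\exp O(j_1^{-\alpha'}+W_j)$. Put
$s=(P\tau)^{-\nu}$. Letting $\tau\downarrow0$ and then $j_1\to\infty$ gives, for
small fixed $t>0$ and either sign,
\begin{equation}\label{entrance}
W_{\lfloor ts\rfloor}=t^\mu\exp[O(t^\mu)+o_\tau(1)].
\end{equation}

\emph{Limit.} At times $t=j/s$ bounded away from zero, Eq.~\eqref{diff} is an
Euler scheme for the equation in \eqref{ode}. Its variables are $(z_j,sd_j)$,
and its errors vanish uniformly on bounded sets. By Eq.~\eqref{entrance},
subsequential limits exist on an interval $(0,t_0]$. They satisfy $z,z'\ge0$ and
$(\mu-1)z+tz'\sim(2\mu-1)t^\mu$ as $t\downarrow0$.

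In the time $\log t$, the pair $(z,tz')$ solves an autonomous system with a
saddle at the origin, of exponents $\mu$ and $1-\mu$. The limit lies on the
positive branch of its unstable manifold, where $tz'\sim\mu z$. This branch is
unique up to rescaling $t$, and the normalization $z\sim t^\mu$ fixes the scale.
So $z_\pm$ is unique, and convergence holds on compact subsets of its interval
of existence.

\emph{Ordered side.} Since $0<z_+''\le(1-c)/t^2$, the limit $z_+'(\infty)$ is
positive and finite. Use Eq.~\eqref{endpoint} at $m=\lfloor ts\rfloor$, where
$u_m^c=O(1/m)$, and let $t\to\infty$. This gives $sbE_+\to z_+'(\infty)$.

\emph{Disordered side.} The function $z_-$ is convex and increasing. If it were
global, it would grow at least linearly and eventually satisfy
$z_-''\ge e^{z_-}$, which is impossible. So it blows up at some $T_-<\infty$,
and $z_-'\to\infty$ there. For $t<T_-$, exit has not occurred by
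$m=\lfloor ts\rfloor$ when $\tau$ is small. Moreover
$-su_m\to\mathcal Q:=z_-'(t)-(1-c)/t$, while $sv_m\ge1/C$ and $a_j\le C/s$ for
$j\ge m$. For $t$ near $T_-$, Lemma~\ref{lem:exit} gives
$\limsup(N-m)/s\le C\mathcal Q^{-1}\log\mathcal Q$. Letting $t\uparrow T_-$
yields $N/s\to T_-$. With Eq.~\eqref{stop}, this proves Eq.~\eqref{nu}, with
$\kappa_J=z_+'(\infty)P^\nu/b$.

\subsection{The borderline and linear cusps: rows 3--5}

Here $j^2\rho_j\to0$ and $ju_j^c\to0$. Consider indices up to which $z_j\le2$,
and put $Y_j=z_j/d_j$. Equation~\eqref{diff} first gives
$Y_{j+1}\le(1+C\rho_j)(Y_j+2)$, so $Y_j\le Cj$. It then gives
\[
\Delta\log d_j=O(j\rho_j),\qquad\Delta Y_j=1+O(|a_j|+j^2\rho_j).
\]
Thus $Y_j\sim j$ uniformly in $\tau$, and $d_j\le C/j$. In rows 4 and 5 the
increments of $\log d_j$ are uniformly summable. In row 3,
$Y_j=j+O(j/\log j)$ and
\[
\Delta\log d_j=2j\rho_j+O\Bigl(\frac1{j\log^2j}+\frac{z_j}{j\log j}\Bigr).
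\]
For $i\le j$, Eq.~\eqref{monotone} gives $z_i\le Cid_i\le Cid_j\le Ci/j$. The
errors summed from $j_1$ to $j$ are therefore $O(1/\log j_1)$. For the main
term, summation by parts and Eq.~\eqref{map} give
\[
\sum_{i<j}i\rho_i\approx\sum_{i\le j}u_i^c-ju_j^c
\approx-\log(jv_j^c)\approx\tfrac12\log\log j,
\]
where $\approx$ means that the difference converges.

The same estimates hold for the tangent. Let $\tau\downarrow0$ at fixed $j_1$,
and then $j_1\to\infty$. For some $P\in(0,\infty)$ we obtain
$d_j\sim P\tau\log j$ in row 3 and $d_j\sim P\tau$ in rows 4 and 5, as
$j\to\infty$ and $\tau\downarrow0$. Put $\hat d=P\tau\log(1/\tau)$ or $P\tau$
accordingly, and $m=\lfloor1/\hat d\rfloor$. Then $z_j\le1+o(1)$ up to $m$, so
the restriction $z_j\le2$ holds, and $d_m\sim\hat d$, $z_m\to1$.
Equation~\eqref{endpoint} gives $bE_+\sim\hat d$.

On the disordered side define $j_*$, in the three rows, by
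\[
j_*\hat d=\tfrac12\log\log(1/\tau),\qquad
j_*\hat d=(c-1)\log(1/\tau),\qquad
j_*\hat d=\hat cj_*^{1-\gamma}/(1-\gamma).
\]
Fix a small $\eta>0$ and put $m'=\lfloor(1-\eta)j_*\rfloor$. Choose $\eta'>0$
with $(1+\eta')(1-\eta)^\gamma<1$. Then
\begin{equation}\label{smallsum}
\sum_{m\le j\le m'}\rho_je^{2(1+\eta')j\hat d}=o(\hat d).
\end{equation}
In rows 3 and 4 this follows from $\rho_j\le C\rho_m$ and
$\rho_m/\hat d^{\,2}=e^{-(2+o(1))j_*\hat d}$. In row 5,
$j\hat d=(j/j_*)^\gamma\hat cj^{1-\gamma}/(1-\gamma)$, so each term is at most
$\exp(-j^{1-\gamma}/C_\eta)$.

As long as $\sum_{m\le i<j}v_i^2$ is below a small multiple of $\hat d$, the map
gives $z_j\le(1+\eta')j\hat d$. Equation~\eqref{smallsum} then improves the sum
to $o(\hat d)$. By induction $N>m'$, $-u_{m'}\sim\hat d$ and
$z_{m'}\sim m'\hat d$.

The critical orbits above satisfy
$\log(\hat d/v_{m'}^c)\le(1+o(1))j_*\hat d$. Hence
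$\log(\hat d/v_{m'})\le(\eta+o(1))j_*\hat d$. Also
$a_j\le(1-\gamma/2)\hat d$ for $j\ge m'$ when $\eta$ and $\tau$ are small.
Lemma~\ref{lem:exit} gives $N-m'\le C(\eta+o(1))j_*$. Thus $N\sim j_*$, and
Eq.~\eqref{stop} gives the last column.

\subsection{Slow negative corrections: row 1}

Put $\omega_j=\sqrt{2|\hat c|\gamma}\,j^{-(1+\gamma)/2}$. Then
$\omega_j^2\sim2\rho_j$ and $1/j\ll\omega_j\ll u_j^c$. Fix a small $\eta>0$ and
let $W_j=z_j+d_j/\omega_j$. Until the first index $m\ge j_0$ with
$W_m\ge\eta$, Eq.~\eqref{diff} gives
\[
\Delta\log W_j=[1+O(\eta)+o(1)]\,\omega_j\qquad(j\to\infty),
\]
uniformly in $\tau$. So, for either sign, $m=[1+O(\eta)+o(1)]j_*$, where
\[
\frac{\sqrt{8|c|\gamma}}{1-\gamma}\,(bj_*)^{(1-\gamma)/2}=\log\frac1\tau .
\]
At $m$, either $d_m\ge\eta\omega_m/2$ or $z_m\ge\eta/2$. In both cases
Eq.~\eqref{monotone} gives $d_j\ge\eta\omega_m/C$ for $j\ge m+1/\omega_m$.
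Consequently $z_j\ge\eta\omega_m(j-m)/C-1$ for $j\ge m$, until exit.

On the ordered side this implies $\sum_{j\ge m}v_j^2\le C\omega_m/\eta$. Since
$u_m=u_m^c+O(\omega_m)$, we get $bE_+\sim u_m^c\sim|\hat c|m^{-\gamma}$. On the
disordered side $v_j=v_j^ce^{z_j}$ reaches $\varepsilon$ within
$C(\log m)/(\eta\omega_m)=o(m)$ further steps, so $N\sim m$. Letting
$\eta\downarrow0$ completes the proof of Theorem~\ref{thm:table}.\hfill$\square$

\section{Exact-tail remainder}

\begin{theorem}[Kosterlitz--Thouless law]
If $J_n=B/n^2$ for all large $n$, then $E_+=\sqrt{\lambda_J\tau}+O(\tau)$ and
Eq.~\eqref{KT} holds.
\end{theorem}
\begin{proof}
Let $I_j=u_j^2-v_j^2$, and let $\Gamma_j$ be the right side of the second
equation in \eqref{map}. Then $\Delta I_j=F_j(X_j)$, where
\[
F_j=v^2\,[\,2u(1-k_j)+k_j^2v^2-(e^{2\Gamma_j}-1+2u)\,].
\]
By (I) and (V), $|F_j|\le Cv^2(|X|^2+\vartheta^j)$ and
$|D^pF_j|\le C(|X|^{4-p}+\vartheta^j)$ for $p=1,2$.

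Let $n=\lfloor\eta/\sqrt\tau\rfloor$, with $\eta$ small and fixed. For
$j_0\le j\le n$, Eq.~\eqref{taylor} gives $u_j\asymp v_j\asymp1/j$ and
\[
F_j(X_j)=F_j(X_j^c)\pm\tau\,DF_j(X_j^c)T_j+O(\tau^2),\qquad
DF_j(X_j^c)T_j=O(j^{-2}).
\]
Thus $\partial_\beta I_j|_{\beta_c}=\Lambda+O(1/j)$ for some $\Lambda$. Summing,
and using $\tau\le Cj^{-2}$,
\begin{equation}\label{invariant}
I_j=\pm\Lambda\tau+O(j^{-3}+\tau/j+\tau^2j)=\pm\Lambda\tau+O(j^{-3}),
\qquad j_0\le j\le n .
\end{equation}
On the ordered side, $|X_j|\le C/n$ for $j\ge n$ and $\sum_{j\ge n}v_j^2\le C/n$.
So $I_j$ changes by a further $O(n^{-3})$, and
$(bE_+)^2=\Lambda\tau+O(\tau^{3/2})$. This identifies $\Lambda=b^2\lambda_J$ and
proves the first assertion.

On the disordered side put $y=\sqrt{\Lambda\tau}$ and $r_j=\sqrt{u_j^2+y^2}$.
We claim that
\begin{equation}\label{hyperbola}
v_j^2=r_j^2+O(r_j^3),\qquad j_0\le j\le N .
\end{equation}
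For $j\le n$ this is Eq.~\eqref{invariant}, since $r_j\asymp1/j$. For $j>n$,
assume $v_i^2\le2r_i^2$ for $n\le i<j$. Then
\[
|I_j-I_n|\le C\sum_{n\le i<j}r_i^2|\Delta u_i|
\le C\int_{u_j}^{u_n}(u^2+y^2)\,du\le Cr_j^3,
\]
because $r_n\asymp y\le r_j$. As $r_j\le3\varepsilon$, the induction closes for
small $\varepsilon$.

Equation~\eqref{hyperbola} gives $\Delta u_j=-r_j^2[1+O(r_j+\vartheta^j)]$. The
angle $\phi_j=\operatorname{arccot}(u_j/y)\in(0,\pi)$ therefore satisfies
$\Delta\phi_j=y[1+O(r_j+\vartheta^j)]$. It starts at $O(y)$ and ends at
$\pi-O(y)$, by (IV). Finally,
\[
\sum_{j_0\le j<N}r_j\le C\int_{-1}^{1}\frac{du}{\sqrt{u^2+y^2}}=O(\log(1/y)).
\]
Hence $N=\pi/y+O(\log(1/y))$. Since $y=b\sqrt{\lambda_J\tau}$,
Eq.~\eqref{stop} gives Eq.~\eqref{KT}. The relation
$m_{\beta_c+\tau}=m_c\sqrt{(1+E_+)/(1+\tau/\beta_c)}$ then gives
Eq.~\eqref{product}.
\end{proof}

\end{document}
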